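\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dif}{\,{\mathrm d}}
\newcommand{\divergence}{\operatorname{div}}
\newcommand{\capacity}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Approximation of Solenoidal Vector Fields]
{Approximation of Solenoidal Vector Fields\\over Arbitrary Bounded Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every divergence-free vector field in $H^1_0(\Omega)$ is a limit of smooth divergence-free fields with compact support in $\Omega$, for every bounded open set $\Omega\subset\R^n$ and every $n\geq2$. Nothing is assumed about the boundary. The result extends to open sets of at most quadratic volume growth, and that rate is sharp. The main step is a new estimate for pressures: composition with a Lipschitz function increases the $H^{-1}(\Omega)$ norm of the gradient at most by the Lipschitz constant times a factor that depends only on $n$. As a consequence, the Stokes problem has exactly one solution of finite energy over every bounded domain.
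\end{abstract}

\maketitle

\section{Introduction}

This article concerns a basic question about the function spaces of incompressible flow. Over an open set $\Omega\subseteq\R^n$ there are two natural spaces of divergence-free velocities with no-slip boundary conditions:
\begin{align*}
 \mathbf V(\Omega)&:=\{u\in H^1_0(\Omega)^n \mid \divergence u=0\},\\
 \mathbf V_0(\Omega)&:=\text{the closure of }\{u\in C^\infty_c(\Omega)^n \mid \divergence u=0\}\text{ in }H^1_0(\Omega)^n.
\end{align*}
We show that they coincide whenever $\Omega$ is bounded.

The equality is classical for Lipschitz domains. One approximates $u$ by test fields and repairs their small divergence with a bounded right inverse of the divergence operator. Over rough domains no such inverse exists. The question matters there too, since for bounded $\Omega$ the two spaces differ precisely when the homogeneous Stokes problem has a non-zero solution in $H^1_0(\Omega)^n$. To our knowledge, it has remained open for general bounded domains, in every dimension $n\geq 2$, since the work of Heywood~\cite{heywood} and of Ladyzhenskaya and Solonnikov~\cite{LS}.

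Our main estimate concerns the pressure. For every open set $\Omega$, every $p\in L^2_{\rm loc}(\Omega)$, and every Lipschitz function $\Phi:\R\to\R$, we prove
\begin{align}\label{intro:chain}
 \|\nabla\Phi(p)\|_{H^{-1}(\Omega)}\leq C(n)\Lip(\Phi)\,\|\nabla p\|_{H^{-1}(\Omega)}.
\end{align}
Thus pressures can be truncated. Over a bounded domain, the gradient of a bounded pressure annihilates $\mathbf V(\Omega)$, and the equality of the two spaces follows by duality. Over a Lipschitz domain, \eqref{intro:chain} follows, with a constant depending on $\Omega$, because $\|\nabla p\|_{H^{-1}}$ is equivalent to the $L^2$ norm of $p$ modulo constants. In general that equivalence fails, and we must find a substitute.

The substitute has an analogue in finite element theory. Gawlik, Holst, and Licht~\cite{GHL} use integration by parts to write degrees of freedom as volume integrals against weight forms, whose supports avoid prescribed facets. Telescoping along chains of simplices, as in Veeser's work~\cite{veeser}, then compares global and local approximation. Our argument is similar, with balls in place of simplices. Our degrees of freedom are weighted means of the pressure. We express the difference of two neighboring means through a weight field that vanishes outside $\Omega$, and we telescope over the scales. This bounds local oscillations of $p$ by $\|\nabla p\|_{H^{-1}}$. An interpolant in the manner of Cl\'ement~\cite{clement} gives the converse bound. Since Lipschitz functions act on oscillations, \eqref{intro:chain} follows.

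The difficulty lies in the weight fields. A set of small capacity can be so finely spread that it meets every ball of the relevant size, and a cut-off function would alter the divergence. We instead superpose straight segments that miss the set. Averaging over their directions gains half a derivative, which is exactly what is needed to bound the cost of the detour by the Newtonian capacity.
\\

We now review earlier work. Heywood~\cite{heywood} recognized that the equality of the two spaces requires proof, and he showed that it can fail over unbounded domains, where a net flux may escape to infinity. Ladyzhenskaya and Solonnikov~\cite{LS} studied both bounded domains and domains with several outlets. We refer to Temam~\cite[Chapter~I]{temam} for bounded Lipschitz domains and to Galdi~\cite[Chapter~III]{galdi} for the history. The right inverse of the divergence is due to Bogovski\u{\i}~\cite{bogovskii}; see also Costabel and McIntosh~\cite{CM}. Acosta, Dur\'an, and Muschietti~\cite{ADM} extended it to John domains. For domains with small, well-separated holes, uniform constructions are known from homogenization, see Allaire~\cite{allaire} and Diening, Feireisl, and Lu~\cite{DFL}.

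In the plane, the stream function links the problem to Hedberg's theorem on spectral synthesis~\cite{hedberg}. \v{S}ver\'ak~\cite{sverak} treated planar domains whose complement has finitely many components. The closest work known to us is by Del~Nin and Wu~\cite{DW}, who study divergence-free fields in $W^{m,q}_0$ over bounded planar sets. For $q\leq2$ they assume that the complement splits into finitely many disjoint closed sets, each connected or Ahlfors regular. In the case of $H^1_0$ we remove all such assumptions, as well as the restriction to the plane. We do not treat exponents other than $q=2$.

Several further ideas are borrowed. The averaging estimate is a variant of that of Golse, Lions, Perthame, and Sentis~\cite{GLPS}. Averaging the energies of projected measures goes back to Kaufman~\cite{kaufman}. Our Hardy inequality combines Maz'ya's capacitary Poincar\'e inequality~\cite{mazya} with Wannebo's absorption argument~\cite{wannebo}. We describe oscillations by pointwise inequalities, as Haj{\l}asz does~\cite{hajlasz}, and we sum over scales as in the inequality of Hedberg and Wolff~\cite{HW}.
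\\

Section~\ref{sec:capacities} collects facts about capacities, and Section~\ref{sec:analysis} the analytical background. Section~\ref{sec:hardy} proves the Hardy inequality. The weight fields are constructed in Section~\ref{sec:weights} and used in Section~\ref{sec:dof} to estimate oscillations. Section~\ref{sec:clement} introduces the interpolant and proves \eqref{intro:chain}. Section~\ref{sec:applications} contains the density theorem and its consequences for the Stokes problem.

\section{Capacities}\label{sec:capacities}

We begin with the quantities that measure how large the complement of the domain is near a point.

\begin{assumption}\label{assumption}
Until Theorem~\ref{thm:homogeneous} we let $n\geq3$, we fix a compact set $D\subset\R^n$, and we write $O:=\R^n\setminus D$. The notation $X\lesssim Y$ means $X\leq CY$ with $C$ depending only on $n$, unless stated otherwise.
\end{assumption}

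Balls $B(x,r)$ are open. We write $r_j:=2^{-j}$ for $j\in\mathbb Z$ and call these radii \emph{dyadic}. The potential of a finite measure $\mu\geq0$ is $U^\mu(x):=\int|x-y|^{2-n}\dif\mu(y)$. The capacity $\capacity(A)$ of a bounded open set $A$ is the supremum of the masses of all $\mu$ with compact support in $A$ and $U^\mu\leq1$. Thus $\capacity(B(x,r))=r^{n-2}$. We use the following classical facts; see~\cite[Chapters~I and~II]{landkof}.
\begin{enumerate}
\item[(C1)] There is an equilibrium measure $\nu_A$, supported in $\overline A$ and of mass $\capacity(A)$, whose potential is at most $1$ everywhere and equals $1$ on $A$. This potential increases with $A$. Moreover, $\nu_A(V)\leq\capacity(A\cap V)$ for open $V$, because $\nu_A$ is the weak limit of the equilibrium measures of a compact exhaustion of $A$.
\item[(C2)] If $U^\mu\geq1$ on $A$, then $\capacity(A)\leq\mu(\R^n)$. If $v\in C_c^\infty(\R^n)$ and $v\geq1$ on $A$, then $\capacity(A)\lesssim\|\nabla v\|^2_{L^2}$.
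\item[(C3)] We have $\int_{B(x,r)}U^\mu\lesssim r^2\mu(\R^n)$. If $U^\mu\leq1$, then also
\[
 \|\nabla U^\mu\|_{L^2}^2+\|U^\mu\|^2_{L^{2n/(n-2)}}\lesssim\mu(\R^n).
\]
\end{enumerate}

We let $\nu_{x,r}$ be the equilibrium measure of $O\cap B(x,r)$ and $w_{x,r}$ its potential. The relative capacity and the Wiener sum are
\begin{align*}
 \kappa(x,r):=r^{2-n}\capacity(O\cap B(x,r))\in[0,1],
 \qquad
 \Lambda(x,r):=\sum_{r_j\leq r}\kappa(x,r_j)\in[0,\infty].
\end{align*}
Both are lower semicontinuous in $x$. We often use that
\begin{align}\label{math:monotone}
 \kappa(y,s)\leq(r/s)^{n-2}\kappa(x,r)\quad\text{if }B(y,s)\subseteq B(x,r),
 \qquad
 \Lambda(x,2r)\leq\Lambda(x,r)+1.
\end{align}
Throughout, $c:=2^{1-n}$.

\begin{theorem}\label{thm:wiener}
Let $s$ be dyadic.
\begin{enumerate}
\item[(a)] If $B(x,r)\subseteq B(z,s)$, then $w_{x,r}(z)\lesssim\Lambda(z,2s)$.
\item[(b)] If $B(z,s)\subseteq B(x,r)$ and $w_{x,r}(z)\leq c$, then
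\[
 \capacity(O\cap B(z,s))\leq2\nu_{x,r}(B(z,2s)),\qquad \Lambda(z,s)\lesssim1.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\nu=\nu_{x,r}$. In case (a), $\nu$ is supported in $B(z,2s)$, and (C1) gives
\[
 U^\nu(z)\lesssim\sum_{r_j\leq2s}r_j^{2-n}\nu(B(z,r_j))\leq\Lambda(z,2s).
\]
In case (b), we have $|y-y'|\geq|z-y'|/2$ for $y\in B(z,s)$ and $y'\notin B(z,2s)$. So the part of $\nu$ outside $B(z,2s)$ has potential at most $2^{n-2}c=1/2$ on $B(z,s)$. The other part therefore has potential at least $1/2$ on $O\cap B(z,s)$, and (C2) gives the first inequality. The same holds for all dyadic radii below $s$, whence
\[
 \Lambda(z,s)\leq2\sum_{r_j\leq s}r_j^{2-n}\nu(B(z,2r_j))\lesssim U^\nu(z)\leq c.\qedhere
\]
\end{proof}

\section{Background in Analysis}\label{sec:analysis}

This section recalls some standard inequalities and introduces a norm for functions of position and direction.

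For any open set $\Omega$, the space $H^1_0(\Omega)$ is the closure of $C_c^\infty(\Omega)$ in the $H^1$ norm, and $H^{-1}(\Omega)$ is its dual. In particular, for $p\in L^2_{\rm loc}(\Omega)$,
\[
 \|\nabla p\|_{H^{-1}(\Omega)}=\sup\Big\{\int_\Omega p\divergence u \;\Big|\; u\in C_c^\infty(\Omega)^n,\ \|u\|_{H^1}\leq1\Big\}.
\]
By the theorems of de~Rham and Ne\v{c}as~\cite[Section~I.1]{temam}, every $f\in H^{-1}(\Omega)^n$ that vanishes on $\mathbf V_0(\Omega)$ is the gradient of some $p\in L^2_{\rm loc}(\Omega)$.

We write $\mathcal M$ for the uncentered Hardy--Littlewood maximal operator, which is bounded on $L^t(\R^n)$ for $t>1$. Maz'ya's inequality~\cite{mazya} states that
\begin{align}\label{math:mazya}
 \kappa(x,r)\int_{B(x,r)}|v|^2\lesssim r^2\int_{B(x,2r)}|\nabla v|^2,
 \qquad v\in C_c^\infty(\interior D).
\end{align}
Indeed, if the mean $\bar v$ of $v$ over $B(x,2r)$ is not zero, one applies (C2) to a cut-off of $1-v/\bar v$, and then uses Poincar\'e's inequality.
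\\

Let $\Sph$ be the unit sphere, and let $\Pi_\theta$ be the orthogonal projection onto $\theta^\perp$ for $\theta\in\Sph$. For a function $f$ on $\R^n\times\Sph$ we measure half a derivative across the direction $\theta$:
\[
 \tn f^2:=\int_{\Sph}\int_{\R^n}\Big(|f(x,\theta)|^2+\int_{\theta^\perp}\frac{|f(x+y,\theta)-f(x,\theta)|^2}{|y|^{n}}\dif y\Big)\dif x\dif\theta.
\]
By Plancherel's theorem, $\tn f^2$ is comparable to $\iint(1+|\Pi_\theta\xi|)|\hat f(\xi,\theta)|^2\dif\xi\dif\theta$, where $\hat f$ is the Fourier transform in $x$. Hence, if $f$ does not depend on $\theta$,
\begin{align}\label{math:interpolation}
 \tn f^2\lesssim\|f\|_{L^2}\|f\|_{H^1}.
\end{align}
The definition directly gives the product rules
\begin{align}\label{math:products}
\begin{split}
 \tn{fg}&\lesssim\|g\|_{L^\infty}\tn f+\|f\|_{L^\infty}\tn g,\\
 \tn{fg}&\lesssim(\|g\|_{L^\infty}+\|\nabla_xg\|_{L^\infty})\tn f.
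\end{split}
\end{align}
The following is an averaging estimate in the sense of~\cite{GLPS}.

\begin{theorem}\label{thm:averaging}
We have $\big\|\int_{\Sph}f(\cdot,\theta)\dif\theta\big\|_{H^1(\R^n)}\lesssim\tn f+\tn{\theta\cdot\nabla_xf}$.
\end{theorem}

\begin{proof}
Put $W(\xi,\theta):=(1+|\Pi_\theta\xi|)(1+(\theta\cdot\xi)^2)$. Where $|\theta\cdot\xi|\geq|\xi|/2$ we have $W\gtrsim(1+|\xi|)^2$. Elsewhere $|\Pi_\theta\xi|\geq|\xi|/2$. Since $\int_{\Sph}(1+(\theta\cdot\xi)^2)^{-1}\dif\theta\lesssim(1+|\xi|)^{-1}$, we get $\int_{\Sph}W^{-1}\dif\theta\lesssim(1+|\xi|)^{-2}$. By the Cauchy--Schwarz inequality,
\[
 (1+|\xi|)^2\Big|\int_{\Sph}\hat f\dif\theta\Big|^2\lesssim\int_{\Sph}W|\hat f|^2\dif\theta.
\]
Integration over $\xi$ finishes the proof.
\end{proof}

\section{A Capacitary Hardy Inequality}\label{sec:hardy}

Hardy's inequality with the distance to the boundary fails for general domains. We need a version that always holds. Its weight is
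\[
 \Theta(x):=\sum_{j\in\mathbb Z}\frac{\kappa(x,r_j)}{r_j},
\]
which is locally bounded in $\interior D$.

We fix a radial function $b\in C_c^\infty(B(0,1))$ with $b\geq0$, $b(0)>0$, and integral one. We set $b_{x,r}(y):=r^{-n}b((y-x)/r)$ and introduce the smooth functions
\[
 k_j(x):=\int\kappa(y,r_j)\,b_{x,r_j}(y)\dif y.
\]
By \eqref{math:monotone},
\begin{align}\label{math:kj}
 \kappa(x,r_{j+1})\lesssim k_j(x)\leq1,
 \qquad
 k_j(x)+r_j|\nabla k_j(x)|\lesssim\kappa(x,r_{j-1}).
\end{align}
On a compact subset of $\interior D$, the $k_j$ vanish for all large $j$.

\begin{theorem}\label{thm:hardy}
For all $u\in C_c^\infty(\interior D)$ we have $\|\Theta u\|_{L^2}\lesssim\|\nabla u\|_{L^2}$.
\end{theorem}

\begin{proof}
Fix $J\in\mathbb Z$ and $\alpha\in(0,1/4]$. Implicit constants depend on neither. Define
\[
 T_j:=\sum_{J\leq i\leq j}\frac{k_i}{r_i},\qquad\Gamma_j:=\sum_{J\leq i\leq j}k_i,
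\]
with empty sums equal to zero. Let $T$ and $\Gamma$ be the limits as $j\to\infty$. They are smooth in $\interior D$. By \eqref{math:kj}, we have $|\nabla\Gamma|\lesssim T+r_J^{-1}$ and $|\nabla\Gamma_j|\lesssim r_j^{-1}$.

We first claim that, in $\interior D$,
\begin{align}\label{math:hardy:pointwise}
 T^2e^{\alpha\Gamma}\lesssim\sum_{j\geq J}\frac{k_j}{r_j}\,T_j\,e^{\alpha\Gamma_j}.
\end{align}
At a point with $T>0$, let $l$ be the first index with $T_l\geq T/2$. Then $\Gamma-\Gamma_l\leq r_lT\leq2r_lT_l\leq4$, because $k_i\leq1$. Also $\sum_{j\geq l}k_j/r_j\geq T/2$. So the terms with $j\geq l$ already give \eqref{math:hardy:pointwise}.

Let $v\in C_c^\infty(\interior D)$ and $j\geq J$. We tile $\R^n$ by cubes $Q$ of diameter $r_j$ with centers $x_Q$. On $Q$ we have $k_j\lesssim\kappa(x_Q,3r_j)$. For $x\in Q$, $z\in B(x_Q,6r_j)$, and $i\leq j$, we have
\[
 |\Gamma_j(x)-\Gamma_j(z)|\lesssim1,\qquad k_i(x)\lesssim\kappa(z,16r_i)\lesssim k_{i-5}(z).
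\]
We apply \eqref{math:mazya} on each $B(x_Q,3r_j)$ and sum over $Q$, which yields
\[
 \int|v|^2\frac{k_j}{r_j}T_je^{\alpha\Gamma_j}
 \lesssim\int|\nabla v|^2\sum_{J\leq i\leq j}2^{i-j}k_{i-5}\,e^{\alpha\Gamma_j}.
\]
Next we sum over $j$. Since $\Gamma_j\leq\Gamma_{i-5}+j-i+5$ and $e^\alpha\leq e^{1/4}<2$, the resulting weight on the right is bounded by a multiple of
\[
 \sum_{i\geq J}k_{i-5}e^{\alpha\Gamma_{i-5}}
 \lesssim1+\alpha^{-1}\sum_{i\geq J}\big(e^{\alpha\Gamma_i}-e^{\alpha\Gamma_{i-1}}\big)
 \lesssim\alpha^{-1}e^{\alpha\Gamma}.
\]
Together with \eqref{math:hardy:pointwise}, this shows $\int|v|^2T^2e^{\alpha\Gamma}\lesssim\alpha^{-1}\int|\nabla v|^2e^{\alpha\Gamma}$. For $v=ue^{-\alpha\Gamma/2}$ we obtain
\[
 \int|u|^2T^2\lesssim\alpha^{-1}\int|\nabla u|^2+\alpha\int|u|^2\big(T^2+r_J^{-2}\big).
\]
We choose $\alpha$ so small, depending on $n$, that the term with $T^2$ can be absorbed. Then we let $J\to-\infty$. The limit of $T$ dominates a multiple of $\Theta$ by \eqref{math:kj}.
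\end{proof}

\section{Weight Fields with Prescribed Divergence}\label{sec:weights}

In this section we transport one density to another while avoiding a set of small capacity. We work on the unit ball $B:=B(0,1)$ and write $2B:=B(0,2)$.

Let $\sigma(x,\theta)$ be bounded, even in $\theta$, and constant along the lines $x+\R\theta$. It defines a symmetric kernel $\sigma(x,y):=\sigma(x,(y-x)/|y-x|)$. For bounded functions $k,k'$ with compact support we set
\[
 \mathcal B_\sigma(k,k')(x):=\int_{\Sph}\theta\,\sigma(x,\theta)\int_0^\infty\!\!\int_0^\infty k(x-s\theta)\,k'(x+t\theta)\,(s+t)^{n-1}\dif s\dif t\dif\theta.
\]
For $\sigma=1$ this is Bogovski\u{\i}'s formula~\cite{bogovskii}. The field is antisymmetric in $(k,k')$ and is supported in the convex hull of the two supports. For a test function $\psi$, write $\psi(z)-\psi(y)$ as an integral along the segment from $y$ to $z$, and use polar coordinates for $z-y$. This gives
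\[
 \int\mathcal B_\sigma(k,k')\cdot\nabla\psi=\iint\sigma(y,z)k(y)k'(z)(\psi(z)-\psi(y))\dif y\dif z,
\]
which means
\begin{align}\label{math:divergence}
 \divergence\mathcal B_\sigma(k,k')(x)=k(x)\int\sigma(x,y)k'(y)\dif y-k'(x)\int\sigma(x,y)k(y)\dif y.
\end{align}

\begin{theorem}\label{thm:weights}
For every $M\geq1$ there exists $\delta>0$, depending only on $n$ and $M$, with the following property. Let $\nu$ be a measure of mass at most $\varepsilon^2$ whose potential $w$ is at most $1$, and put
\[
 Y:=\{x\in\overline B\mid w(x)\leq\delta\}.
\]
Let $b_1,b_2\in C_c^\infty(B)$ have $C^1$ norm at most $M$. Let $\beta_1,\beta_2\in H^1(\R^n)$ vanish outside $Y$ and satisfy, for some $L\geq1$,
\[
 \int\beta_l=1,\qquad|\beta_l|\leq2M,\qquad\|\beta_l-b_l\|_{H^1}\leq L\varepsilon,\qquad l=1,2.
\]
Then there exists $\Xi\in H^1(\R^n)^n$, vanishing almost everywhere outside $B$ and on $\{w\geq c\}$, such that
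\[
 \divergence\Xi=\beta_1-\beta_2,\qquad\|\Xi-\mathcal B_1(b_1,b_2)\|_{H^1}\leq C_\Xi\,\varepsilon.
\]
Here $C_\Xi$ depends only on $n$, $M$, and $L$.
\end{theorem}

\begin{proof}
In this proof, implicit constants may depend on $M$ and $L$. We fix $\zeta\in C_c^\infty(2B)$ with $\zeta=1$ on $\overline B$.

\emph{Step 1: a cut-off on the space of lines.} Define
\[
 U(x,\theta):=\int|\Pi_\theta(x-y)|^{2-n}\dif\nu(y),\qquad a:=\min(1,U/c),\qquad m:=1-a.
\]
These functions are even in $\theta$ and constant along lines. Projections shorten distances, so $U(x,\theta)\geq w(x)$. Hence $m(x,\theta)=0$ whenever $w(x)\geq c$.

If $\varphi$ is the angle between $\theta$ and $z$, then $|\Pi_\theta z|=|z|\sin\varphi$, and the surface measure of $\Sph$ has the density $\sin^{n-2}\varphi$ in that variable. Therefore
\begin{align}\label{math:projection}
 \int_{\Sph}U(x,\theta)\dif\theta=C(n)\,w(x).
\end{align}
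On the hyperplane $\theta^\perp$, the function $U(\cdot,\theta)$ is a multiple of the Riesz potential of order one of the projected measure. Its squared $H^{1/2}(\theta^\perp)$ seminorm is thus a multiple of the energy $\int U(x,\theta)\dif\nu(x)$. Truncation does not increase this seminorm, and $a^2\leq U/c$. So \eqref{math:projection} and (C3) give
\begin{align}\label{math:asmall}
 \tn{\zeta a}^2+\tn{(\theta\cdot\nabla\zeta)a}^2\lesssim\int w\dif\nu+\int_{2B}w\lesssim\varepsilon^2.
\end{align}
For $k$ supported in $\overline B$ we put $\mathcal Ak(x):=\int a(x,y)k(y)\dif y$. Polar coordinates and \eqref{math:projection} show that
\begin{align}\label{math:schur}
 \int_Ba(x,y)\dif y\leq C(n)\,\delta,\qquad x\in Y.
\end{align}

\emph{Step 2: bounds in $H^1$.} Write $\langle f\rangle:=\tn f+\varepsilon\|f\|_{L^\infty}$. We call $g$ \emph{tame} if $g=g'+g''$ with
\[
 \|g'\|_{L^\infty}+\|\nabla_xg'\|_{L^\infty}\lesssim1,\qquad\|g''\|_{L^\infty}\lesssim1,\qquad\tn{g''}\lesssim\varepsilon.
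\]
The functions $b_l$, $\beta_l$, $\zeta a$, $(\theta\cdot\nabla\zeta)a$, and $\zeta m$ are tame. By \eqref{math:products},
\begin{align}\label{math:tame}
 \langle fg\rangle\lesssim\langle f\rangle\qquad\text{for tame }g.
\end{align}
For $k\in H^1\cap L^\infty$ supported in $\overline B$ we define
\[
 R_{-1}^\pm k:=k,\qquad R_i^\pm k(x,\theta):=\int_0^3k(x\pm t\theta)\,t^i\dif t,\quad0\leq i\leq n-1.
\]
By translation invariance, $\langle R_i^\pm k\rangle\lesssim\langle k\rangle$, and $R_i^\pm k$ is tame if $k$ is $b_l$ or $\beta_l$. For $x\in2B$ the integral equals the one over $(0,\infty)$. So there $\theta\cdot\nabla_xR_i^\pm k$ is a multiple of $R_{i-1}^\pm k$ for $i\geq0$.

Let $\sigma$ be $m$ or $a$, and expand $(s+t)^{n-1}$. Since $\theta\cdot\nabla_x\sigma=0$, both the integrand of $\mathcal B_\sigma(k,k')$ over $\Sph$ and its derivative in the direction $\theta$ are linear combinations of the terms
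\[
 \theta\,(\zeta\sigma)\,(R_i^-k)\,(R_{i'}^+k'),\qquad-1\leq i,i'\leq n-1.
\]
Here we could insert $\zeta$ because the untruncated products vanish outside $\overline B$. Similarly, $\zeta\mathcal Ak=\int_{\Sph}\zeta a\,R^+_{n-1}k\dif\theta$, and the derivative of this integrand in the direction $\theta$ is
\[
 (\theta\cdot\nabla\zeta)a\,R_{n-1}^+k-(n-1)\,\zeta a\,R_{n-2}^+k.
\]
Now Theorem~\ref{thm:averaging}, \eqref{math:asmall}, and \eqref{math:tame} give, for $k'\in\{b_1,b_2,\beta_1,\beta_2\}$,
\begin{gather}
 \|\mathcal B_m(k,k')\|_{H^1}+\|\zeta\mathcal Ak\|_{H^1}\lesssim\langle k\rangle,\label{math:bound:one}\\
 \|\mathcal B_a(b_1,b_2)\|_{H^1}+\|\zeta\mathcal Ak'\|_{H^1}\lesssim\varepsilon.\label{math:bound:two}
\end{gather}

\emph{Step 3: correction of the divergence.} Our first approximation is $\mathcal B_m(\beta_1,\beta_2)$. We have
\[
 \mathcal B_m(\beta_1,\beta_2)-\mathcal B_1(b_1,b_2)=\mathcal B_m(\beta_1-b_1,\beta_2)+\mathcal B_m(b_1,\beta_2-b_2)-\mathcal B_a(b_1,b_2),
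\]
and the $H^1$ norm of the right-hand side is $\lesssim\varepsilon$ by \eqref{math:bound:one} and \eqref{math:bound:two}. Define the residuals
\[
 g_0:=\beta_1\mathcal A\beta_2-\beta_2\mathcal A\beta_1,\qquad g_{i+1}:=g_i\,\mathcal A\beta_1-\beta_1\mathcal Ag_i.
\]
They vanish outside $Y$, and they have integral zero because the kernel $a$ is symmetric. By \eqref{math:divergence},
\begin{align}\label{math:residuals}
 \divergence\mathcal B_m(\beta_1,\beta_2)=\beta_1-\beta_2-g_0,\qquad\divergence\mathcal B_m(g_i,\beta_1)=g_i-g_{i+1}.
\end{align}
From \eqref{math:bound:two} we get $\|g_0\|_{L^\infty}\lesssim1$ and $\|g_0\|_{H^1}\lesssim\varepsilon$.

By \eqref{math:schur} and Schur's test, $\mathcal A$ has norm at most $C(n)\delta$ on $L^\infty(Y)$ and on $L^2(Y)$. We fix $\delta$ such that $2MC(n)\delta\leq1/4$. Then $|\mathcal A\beta_1|\leq1/4$ on $Y$, and each iteration reduces the $L^\infty$ and $L^2$ norms by at least one half. Hence
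\[
 \|g_i\|_{L^\infty}\lesssim2^{-i},\qquad\|g_i\|_{L^2}\lesssim2^{-i}\varepsilon.
\]
Note that $\nabla g_i=0$ almost everywhere outside $Y$. The product rule, the splitting $\beta_1=b_1+(\beta_1-b_1)$, and the bounds \eqref{math:bound:one} and \eqref{math:bound:two} show inductively that $g_{i+1}\in H^1$ and
\[
 \|g_{i+1}\|_{H^1}\leq\tfrac14\|g_i\|_{H^1}+C\langle g_i\rangle\leq\tfrac12\|g_i\|_{H^1}+C'2^{-i}\varepsilon.
\]
The last step uses \eqref{math:interpolation} and Young's inequality. It follows that $\sum_i\langle g_i\rangle\lesssim\varepsilon$. By \eqref{math:bound:one}, the series
\[
 \Xi:=\mathcal B_m(\beta_1,\beta_2)+\sum_{i\geq0}\mathcal B_m(g_i,\beta_1)
\]
converges in $H^1$ and satisfies the stated estimate. Its divergence is $\beta_1-\beta_2$ by \eqref{math:residuals}. Every term vanishes outside $\overline B$ and on $\{w\geq c\}$.
\end{proof}

\section{Degrees of Freedom and Oscillation of the Pressure}\label{sec:dof}

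We now use the weight fields to compare values of the pressure at different points. For a threshold $\delta_1>0$ and dyadic $r$, we call a point $x$ \emph{$r$-regular} if
\[
 \Lambda(x,2^8r)\leq\delta_1.
\]
Such a point is also $s$-regular for all dyadic $s\leq r$.

\begin{theorem}\label{thm:oscillation}
There exists $\delta_1>0$, depending only on $n$, for which the following holds. Let $p$ be bounded and continuous on $\R^n$, and let $F\in L^2(\R^n)^{n\times n}$ satisfy
\begin{align}\label{math:pressure}
 \int p\divergence\Xi=\int F:\nabla\Xi
\end{align}
for all $\Xi\in H^1(\R^n)^n$ that vanish almost everywhere in $O$. Then there exists $N:\R^n\to[0,\infty)$ with $\|N\|_{L^2}\lesssim\|F\|_{L^2}$ such that, for every dyadic $r$,
\begin{align}\label{math:oscillation}
 |p(x)-p(y)|\leq N(x)+N(y)\quad\text{if $x,y$ are $r$-regular and }|x-y|\leq r.
\end{align}
\end{theorem}

\begin{proof}
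We use two auxiliary functions. With $t:=2n/(n+2)\in(1,2)$, let
\[
 G:=(\mathcal M|F|^t)^{1/t},\qquad\varpi:=\sum_{i,l}\partial_i\partial_l\Delta^{-1}F_{il}.
\]
Both have $L^2$ norm $\lesssim\|F\|_{L^2}$. For a constant $C_0=C_0(n)$ chosen below, we put
\begin{gather*}
 G_j:=G\,\mathbf 1_{\{\Lambda(\cdot,r_j)\leq C_0\}},\qquad X_j:=\{x\mid\Lambda(x,8r_j)\leq\delta_1\},\\
 e_j(x):=\mathbf 1_{X_j}(x)\Big(\kappa(x,r_j)\,r_j^{-n}\int_{B(x,r_j)}G_j^2\Big)^{1/2},\qquad E:=\sum_{j\in\mathbb Z}e_j.
\end{gather*}

\emph{Step 1: the degrees of freedom.} Let $M=M(n)\geq 1$ bound the $C^1$ norms of $b_{0,1/2}$ and $b_{0,1/4}$, and let $\delta$ be given by Theorem~\ref{thm:weights}. We define
\[
 \beta_{y,s}:=Z_{y,s}^{-1}\,(1-w_{y,16s}/\delta)_+\,b_{y,s},\qquad P(y,s):=\int p\,\beta_{y,s},
\]
where $Z_{y,s}$ normalizes the integral to one. By (C3), $0\leq1-Z_{y,s}\lesssim\kappa(y,16s)/\delta$. We use these definitions only when $\kappa(y,16s)\lesssim\delta_1$, so $Z_{y,s}\geq1/2$ if $\delta_1$ is small.

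Let $x$ be $r$-regular and write $r_j=32r$, so that $x\in X_j$. Suppose that either $(y,s)=(x,r/2)$, or $s=r$ and $|x-y|\leq r$. We claim that
\begin{align}\label{math:step}
 \Big|P(y,s)-P(x,r)-\int F:\nabla\mathcal B_1(b_{y,s},b_{x,r})\Big|\lesssim e_j(x).
\end{align}
By scaling and translation we may assume that $B(x,2r)$ is the unit ball $B$. Let $\nu=\nu_{x,4r}$ and $w=w_{x,4r}$. The balls $B(y,16s)$ and $B(x,16r)$ contain $B(x,4r)$ and lie in $B(x,32r)$. By (C1), both $\beta_{y,s}$ and $\beta_{x,r}$ therefore vanish where $w>\delta$. By (C3), they differ from $b_{y,s}$ and $b_{x,r}$ by $\lesssim\delta^{-1}\kappa(x,r_j)^{1/2}$ in $H^1$. So Theorem~\ref{thm:weights} applies with $\varepsilon^2=C(n)\kappa(x,r_j)$ and $L=L(n)$. The resulting field $\Xi$ vanishes in $O$, because $w=1$ on $O\cap B$. Thus
\[
 P(y,s)-P(x,r)=\int F:\nabla\Xi.
\]

We split $B$ into $B':=B\cap\{w<c\}$ and $B'':=B\setminus B'$. By Theorem~\ref{thm:wiener}(b) and \eqref{math:monotone}, there is $C_0(n)$ with $\Lambda(z,r_j)\leq C_0$ for all $z\in B'$. Hence $G=G_j$ on $B'$. Since $|F|\leq G$ almost everywhere, the part of the error in \eqref{math:step} that comes from $B'$ is $\lesssim\varepsilon\|G_j\|_{L^2(B)}$.

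On $B''$ we have $\nabla\Xi=0$ almost everywhere, and $|\nabla\mathcal B_1(b_{y,s},b_{x,r})|\lesssim1$. By H\"older's inequality and (C3), this part of the error is at most a multiple of
\[
 \int_{B''}|F|\leq c^{-1}\|w\|_{L^{2n/(n-2)}}\|F\|_{L^t(B)}\lesssim\varepsilon\inf_BG.
\]
For small $\delta_1$, (C3) also gives $|B'|\geq|B|/2$, so that $\inf_BG\lesssim\|G_j\|_{L^2(B)}$. This proves \eqref{math:step}.

\emph{Step 2: telescoping.} Take $(y,s)=(x,r/2)$. The field $\mathcal B_1(b_{x,r/2},b_{x,r})$ is equivariant under the orthogonal maps that fix $x$. It is therefore a radial field with compact support, and so equals $\nabla\Delta^{-1}(b_{x,r/2}-b_{x,r})$. The integral in \eqref{math:step} becomes $\int\varpi\,(b_{x,r/2}-b_{x,r})$. We sum over all dyadic radii up to $r$. Since $P(x,s)\to p(x)$ as $s\to0$, we find
\[
 |p(x)-P(x,r)|\lesssim\mathcal M\varpi(x)+E(x)\qquad\text{for $r$-regular }x.
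\]
For $s=r$ and $|x-y|\leq r$, the estimate \eqref{math:step} gives $|P(y,r)-P(x,r)|\lesssim G(x)+E(x)$. Hence \eqref{math:oscillation} holds with
\[
 N:=\min\big(C(n)(\mathcal M\varpi+G+E),\ \|p\|_{L^\infty}\big).
\]

\emph{Step 3: summation over the scales.} It remains to show $\|E\|_{L^2}\lesssim\|G\|_{L^2}$. Fix $j\in\mathbb Z$ and an integer $l\geq0$. By \eqref{math:monotone}, both $G_j$ and $G_{j+l}$ are bounded by
\[
 G_{j,l}:=G\,\mathbf 1_{\{\Lambda(\cdot,r_j)\leq C_0+l\}}.
\]
We tile $\R^n$ by cubes $Q$ of diameter $r_j$ with centers $x_Q$. Let $B_Q:=B(x_Q,2r_j)$, let $\nu_Q$ be the equilibrium measure of $O\cap B_Q$, and let $\gamma_Q$ be its mass. On $Q$ we have
\[
 e_j\leq r_j^{1-n}\gamma_Q^{1/2}\|G_{j,l}\|_{L^2(B_Q)}.
\]
For $x\in Q\cap X_j$, Theorem~\ref{thm:wiener}(a) gives $U^{\nu_Q}(x)\lesssim\delta_1$. So $U^{\nu_Q}(x)\leq c$ if $\delta_1$ is small, and Theorem~\ref{thm:wiener}(b) gives
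\[
 \kappa(x,r_{j+l})\leq2r_{j+l}^{2-n}\,\nu_Q(B(x,2r_{j+l})).
\]
By Fubini's theorem, $\int_{Q\cap X_j}\kappa(x,r_{j+l})\dif x\lesssim r_{j+l}^2\gamma_Q$. The Cauchy--Schwarz inequality then yields
\[
 \int_{Q\cap X_j}e_{j+l}\lesssim r_{j+l}\,\gamma_Q^{1/2}\|G_{j,l}\|_{L^2(B_Q)}.
\]
Since $r_j^{2-n}\gamma_Q\lesssim\kappa(z,4r_j)$ for $z\in B_Q$, and the balls $B_Q$ have bounded overlap, we conclude
\[
 \int e_je_{j+l}\lesssim2^{-l}\int\kappa(z,4r_j)\,G_{j,l}(z)^2\dif z.
\]
For each $z$, the sum of $\kappa(z,4r_j)$ over all $j$ with $\Lambda(z,r_j)\leq C_0+l$ is at most $C_0+l+2$. Therefore
\[
 \|E\|_{L^2}^2\leq2\sum_{l\geq0}\sum_j\int e_je_{j+l}\lesssim\sum_{l\geq0}2^{-l}(1+l)\|G\|_{L^2}^2\lesssim\|G\|_{L^2}^2.\qedhere
\]
\end{proof}

\begin{remark}
It is essential that the weight fields avoid the whole set $\{w\geq c\}$ and not only $O$. This lets us replace $G$ by $G_j$. Otherwise, Step~3 would produce the weight $\sum_j\kappa(z,r_j)$, which is unbounded.
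\end{remark}

\section{A Cl\'ement-type Interpolant}\label{sec:clement}

We turn to the converse estimate. From the oscillation bound alone, we construct a smooth approximation whose gradient is controlled by the Hardy weight. The threshold $\delta_1$ is that of Theorem~\ref{thm:oscillation}.

\begin{theorem}\label{thm:interpolant}
Let $q$ be continuous on $\R^n$, let $N:\R^n\to[0,\infty)$ be square integrable, and suppose that \eqref{math:oscillation} holds with $q$ in place of $p$. Then there exists $\mathcal Iq\in C^\infty(\interior D)$ such that
\[
 |q-\mathcal Iq|\leq N,\qquad|\nabla\mathcal Iq|\lesssim\Theta N\qquad\text{in }\interior D.
\]
Moreover, for all $u\in C_c^\infty(\interior D)^n$,
\begin{align}\label{math:converse}
 \Big|\int q\divergence u\Big|\lesssim\|N\|_{L^2}\|\nabla u\|_{L^2}.
\end{align}
\end{theorem}

\begin{proof}
We first build a partition of unity over the scales. The functions $W_j:=\sum_{i\geq j}k_i$ are smooth in $\interior D$, and $\Lambda(\cdot,r_{j+1})\lesssim W_j$ by \eqref{math:kj}. So there is $\delta_2=\delta_2(n)>0$ such that every point of
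\[
 A_j:=\{x\in\interior D\mid W_{j+1}(x)\leq\delta_2\}
\]
is $r_{j+10}$-regular. Let $\chi$ be smooth and non-increasing, with $\chi=1$ near $0$ and $\chi=0$ on $[\delta_2,\infty)$. Put
\[
 \eta_j:=\chi(W_{j+1})-\chi(W_j)\geq0.
\]
Outside $A_j$, both $\eta_j$ and $\nabla\eta_j$ vanish. On compact subsets of $\interior D$ we have $W_j=0$ for large $j$. Since $D$ is bounded, $W_j\to\infty$ uniformly as $j\to-\infty$. Hence the $\eta_j$ form a locally finite partition of unity on $\interior D$. We have $\eta_j\lesssim k_j$ and
\[
 \nabla\eta_j=\big(\chi'(W_{j+1})-\chi'(W_j)\big)\nabla W_{j+1}-\chi'(W_j)\nabla k_j.
\]
The sequence $W_j$ is monotone, so $\sum_j|\chi'(W_{j+1})-\chi'(W_j)|\leq\int|\chi''|$. With \eqref{math:kj}, we obtain
\begin{align}\label{math:partition}
 \sum_j\Big(\frac{\eta_j}{r_j}+|\nabla\eta_j|\Big)\lesssim\Theta.
\end{align}

For each $j$, let $\{\psi_{j,i}\}_i$ be a smooth, non-negative partition of unity on $\R^n$, with supports of diameter at most $r_{j+10}$ and with $\sum_i|\nabla\psi_{j,i}|\lesssim r_j^{-1}$. By \eqref{math:oscillation}, the compact intervals
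\[
 [q(x)-N(x),\,q(x)+N(x)],\qquad x\in A_j\cap\supp\psi_{j,i},
\]
intersect pairwise. They therefore have a common point $q_{j,i}$; if there are no such $x$, we take $q_{j,i}=0$. On $A_j$, the function $q_j:=\sum_iq_{j,i}\psi_{j,i}$ satisfies $|q_j-q|\leq N$ and $|\nabla q_j|\lesssim N/r_j$. We define
\[
 \mathcal Iq:=\sum_j\eta_jq_j.
\]
Then $|q-\mathcal Iq|\leq N$. The gradient bound follows from \eqref{math:partition} and
\[
 \nabla\mathcal Iq=\sum_j\eta_j\nabla q_j+\sum_j(q_j-q)\nabla\eta_j.
\]
Finally, $\int q\divergence u=\int(q-\mathcal Iq)\divergence u-\int\nabla\mathcal Iq\cdot u$, and Theorem~\ref{thm:hardy} gives \eqref{math:converse}.
\end{proof}

Condition \eqref{math:oscillation} is stable under composition with Lipschitz functions. This leads to our main estimate.

\begin{theorem}\label{thm:homogeneous}
Let $n\geq3$, let $\Omega\subseteq\R^n$ be open, and let $\Phi:\R\to\R$ be Lipschitz. Suppose that $p\in L^2_{\rm loc}(\Omega)$ satisfies $|\int p\divergence u|\leq K\|\nabla u\|_{L^2}$ for all $u\in C_c^\infty(\Omega)^n$. Then
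\[
 \Big|\int\Phi(p)\divergence u\Big|\leq C(n)\Lip(\Phi)\,K\,\|\nabla u\|_{L^2},\qquad u\in C_c^\infty(\Omega)^n.
\]
\end{theorem}

\begin{proof}
By the Riesz representation theorem, there is $F\in L^2(\Omega)^{n\times n}$ with $\|F\|_{L^2}\leq K$ and $\int p\divergence v=\int F:\nabla v$ for all $v\in C_c^\infty(\Omega)^n$. Given $u$, we choose compact sets $D,D'\subset\Omega$ with $\supp u\subset\interior D$ and $D\subset\interior D'$. Let $p_\rho$ and $F_\rho$ be the convolutions of $p\mathbf 1_{D'}$ and $F\mathbf 1_{D'}$ with $b_{0,\rho}$. For small $\rho$, these satisfy \eqref{math:pressure}, because $\Xi*b_{0,\rho}\in C_c^\infty(\interior D')^n$ for every admissible $\Xi$.

Theorem~\ref{thm:oscillation} provides a function $N$ for $p_\rho$ with $\|N\|_{L^2}\lesssim K$. Then $\Phi(p_\rho)$ satisfies \eqref{math:oscillation} with $\Lip(\Phi)N$. We apply \eqref{math:converse} and let $\rho\to0$.
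\end{proof}

\begin{corollary}\label{cor:chain}
Let $n\geq2$ and let $\Omega\subseteq\R^n$ be open. Then \eqref{intro:chain} holds for every Lipschitz function $\Phi$ and every $p\in L^2_{\rm loc}(\Omega)$ with $\nabla p\in H^{-1}(\Omega)^n$.
\end{corollary}

\begin{proof}
We regard $p$ as a function on $\widetilde\Omega:=\Omega\times(0,1)\subset\R^{n+1}$ that does not depend on the last variable $t$. For $v=(v',v_{n+1})\in C_c^\infty(\widetilde\Omega)^{n+1}$, the term $p\,\partial_tv_{n+1}$ has integral zero. Poincar\'e's inequality in $t$ thus gives
\[
 \Big|\int_{\widetilde\Omega}p\divergence v\Big|\leq\|\nabla p\|_{H^{-1}(\Omega)}\int_0^1\|v'(\cdot,t)\|_{H^1(\Omega)}\dif t\leq 2\,\|\nabla p\|_{H^{-1}(\Omega)}\|\nabla v\|_{L^2(\widetilde\Omega)}.
\]
We apply Theorem~\ref{thm:homogeneous} on $\widetilde\Omega$ to the test field $(u(x)\psi(t),0)$, where $\psi\in C_c^\infty(0,1)$ is a fixed function of integral one.
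\end{proof}

\section{Applications}\label{sec:applications}

We now return to the two spaces of solenoidal fields and to the Stokes problem. In this section $n\geq2$.

\begin{theorem}\label{thm:density}
Let $\Omega\subseteq\R^n$ be an open set with
\begin{align}\label{math:growth}
 \liminf_{R\to\infty}R^{-2}\,|\Omega\cap B(0,R)|<\infty.
\end{align}
Then $\mathbf V(\Omega)=\mathbf V_0(\Omega)$. In particular, this holds for all bounded open sets, all open sets of finite measure, and all open subsets of the plane.
\end{theorem}

\begin{proof}
Let $u\in\mathbf V(\Omega)$, and let $f\in H^{-1}(\Omega)^n$ vanish on $\mathbf V_0(\Omega)$. By the Hahn--Banach theorem it suffices to show $\langle f,u\rangle=0$. We write $f=\nabla p$ with $p\in L^2_{\rm loc}(\Omega)$ and set
\[
 p_\lambda:=\max(-\lambda,\min(p,\lambda)),\qquad\lambda>0.
\]
By Corollary~\ref{cor:chain}, the gradients $\nabla p_\lambda$ are bounded in $H^{-1}(\Omega)^n$, uniformly in $\lambda$. They converge to $f$ as distributions when $\lambda\to\infty$, and hence weakly in $H^{-1}(\Omega)^n$. So it is enough to prove $\langle\nabla p_\lambda,u\rangle=0$.

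Let $\zeta_R(x):=\zeta(x/R)$, where $\zeta\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. The field $\zeta_Ru$ is a limit in $H^1$ of test fields supported in $\Omega\cap B(0,2R)$, and $p_\lambda$ is square integrable on that set. Therefore
\[
 |\langle\nabla p_\lambda,\zeta_Ru\rangle|=\Big|\int_\Omega p_\lambda\,\nabla\zeta_R\cdot u\Big|
 \lesssim\lambda R^{-1}|\Omega\cap B(0,2R)|^{1/2}\,\|u\|_{L^2(\Omega\setminus B(0,R))}.
\]
By \eqref{math:growth}, the right-hand side tends to zero along some sequence $R\to\infty$. Since $\zeta_Ru\to u$ in $H^1$, the proof is complete.
\end{proof}

\begin{remark}
The exponent $2$ in \eqref{math:growth} cannot be increased when $n\geq3$. The reason is the flux at infinity known from~\cite{heywood,LS}. For $\epsilon\in(0,1]$, let
\[
 \varrho(t):=(1+t^2)^{(1+\epsilon)/(2n-2)},\qquad\Omega:=\{(x',t)\in\R^{n-1}\times\R\mid|x'|<\varrho(t)\}.
\]
The volume of $\Omega\cap B(0,R)$ grows like $R^{2+\epsilon}$. Let $\psi$ be a test function on the unit ball of $\R^{n-1}$ with integral one. The field
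\[
 u:=\varrho^{1-n}\,\psi(x'/\varrho)\,\big(x'\varrho'/\varrho,\,1\big)
\]
is divergence-free, and it lies in $H^1_0(\Omega)^n$ because $\int\varrho^{1-n}\dif t<\infty$. Its flux through $\{t=0\}$ is one, whereas that flux vanishes on $\mathbf V_0(\Omega)$.
\end{remark}

\begin{corollary}
Let $\Omega\subset\R^n$ be any open set of finite measure, and let $f\in H^{-1}(\Omega)^n$. There is exactly one $u\in H^1_0(\Omega)^n$ such that
\[
 -\Delta u+\nabla p=f,\qquad\divergence u=0
\]
in $\Omega$ for some distribution $p$. If $\Omega_1\subseteq\Omega_2\subseteq\cdots$ are open sets with union $\Omega$, then the corresponding solutions $u_i$ over $\Omega_i$, extended by zero, converge to $u$ in $H^1(\Omega)^n$.
\end{corollary}

\begin{proof}
Since $\Omega$ has finite measure, $\int\nabla u:\nabla v$ is an equivalent inner product on $H^1_0(\Omega)^n$. The Riesz representation theorem on $\mathbf V_0(\Omega)$ and de~Rham's theorem give existence. The difference of two solutions lies in $\mathbf V(\Omega)$ and is orthogonal to $\mathbf V_0(\Omega)$, so it vanishes by Theorem~\ref{thm:density}. Finally, $u_i$ is the orthogonal projection of $u$ onto $\mathbf V_0(\Omega_i)$. These spaces increase, and their union is dense in $\mathbf V_0(\Omega)=\mathbf V(\Omega)$.
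\end{proof}

\end{document}
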